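# Large-data global regularity and soliton resolution for Ward's chiral model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ward's chiral model is the energy-critical wave equation in $2+1$ dimensions obtained from the anti-self-dual Yang–Mills equations in split signature by imposing one translation symmetry. We solve its Cauchy problem by a nonlinear Kirchhoff formula, and deduce that all smooth data have global smooth solutions. We then prove global well-posedness in the energy space for data of any size. Finally we prove soliton resolution without symmetry. It holds inside the light cone for all smooth compactly supported data, and on the whole plane for an open dense set of them.

## 1. Introduction

Mason [M] showed that global anti-self-dual Yang–Mills fields in split signature are described by an algebraic ("solitonic") part and a smooth ("radiative") part. He solved the scattering problem for small data, where the algebraic part is absent. Two questions remain. Does large initial data produce a global solution? Does that solution separate into solitons and radiation?

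The four-dimensional equations are ultrahyperbolic. Fields invariant under one non-null translation satisfy a hyperbolic system, the monopole equation $F_A=*D_A\Phi$ on $\mathbb R^{1+2}$. Gauge fixing gives Ward's equation [W] for $J:\mathbb R^{1+2}\to U(n)$:
$$\partial_+P=\partial_yQ,\qquad P=J^{-1}\partial_-J,\quad Q=J^{-1}\partial_yJ,\quad \partial_\pm=\partial_t\pm\partial_x. \tag{1}$$
This is the wave map equation with the extra term $[J^{-1}J_t,J^{-1}J_x]$. That term is orthogonal to $J^{-1}J_t$, so smooth solutions conserve the scale-invariant energy
$$E=\tfrac12\int \big(|J_t|^2+|J_x|^2+|J_y|^2\big).$$
Without the extra term, solutions with values in $S^2\subset SU(2)$ can blow up [KST].

### Previous results

- Villarroel [V], Fokas–Ioannidou [FI] and Dai–Terng–Uhlenbeck [DTU] solved the Cauchy problem for small decaying data. Large families of special global solutions are also constructed in [DTU].
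- Wu [Wu] treated large decaying data on a null plane, assuming that the eigenfunction has finitely many poles and none on the continuous spectrum.
- Czubak [C] proved local well-posedness in $H^s$ for $s>5/4$; see also [BCa]. Almost critical local results in Fourier–Lebesgue spaces are in [GN, T]. The energy space corresponds to $s=1$.
- Exact solitons were constructed and classified in [W, A, DT].

To my knowledge, global regularity for general data, well-posedness at the energy level (even for small energy), and soliton resolution were all open.

### New results

Write $z=x+iy$ and $p=(t,z)$. Let $D$ be the open unit disc. For $\zeta$ in the Riemann sphere $S^2$ put
$$v(\zeta)=\frac{2\zeta}{1+|\zeta|^2},\qquad \kappa(\zeta)=\frac{2}{(1+|\zeta|^2)^2},\qquad \sigma\zeta=1/\bar\zeta .$$
The map $v$ is the orthogonal projection of the round sphere onto $\bar D$. Given data $(J,J_t)|_{t=0}=(J_0,J_1)$, with $J_0^{-1}J_1\in\mathfrak u(n)$, define
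$$V(z,\zeta)=\tfrac14(1-\zeta)\big(i(1-\zeta)Q-(1+\zeta)P\big)\big|_{t=0}. \tag{2}$$

**Theorem 1 (global regularity).** For arbitrary smooth data and every $p$, the linear problem
$$\partial_{\bar\zeta}\psi=t\,\kappa(\zeta)\,V(z-tv(\zeta),\zeta)\,\psi\ \text{ on }S^2,\qquad \psi(p,1)=I \tag{3}$$
has a unique solution. The function
$$J(t,z)=J_0(z+t)\,\psi(t,z,-1) \tag{4}$$
is the unique smooth solution of (1) on $\mathbb R^{1+2}$ with these data. Likewise, the $U(n)$ monopole equation has a global smooth solution, unique up to gauge, for arbitrary smooth data $(A_x,A_y,\Phi)|_{t=0}$.

Let $\mathcal E$ be the set of all finite-energy data $u=(J_0,J_1)$. Convergence in $\mathcal E$ means convergence of $J_0$ in $L^2_{\rm loc}$ and of $(\nabla J_0,J_1)$ in $L^2$. We write $u_k\rightharpoonup u$ if the latter convergence is only weak.

**Theorem 2 (energy space).** The flow on smooth finite-energy data extends uniquely to a continuous map $\mathbb R\times\mathcal E\to\mathcal E$, $(t,u)\mapsto\mathcal F_tu$. This is a one-parameter group. It conserves energy, and its orbits solve (1) in distributions. Each $\mathcal F_t$ is also weakly sequentially continuous.

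For the third theorem we use the vector fields
$$X_1=\partial_t+2\zeta\partial_z,\qquad X_2=\zeta\partial_t+2\partial_{\bar z},\qquad \Xi=\tfrac12(X_2-\zeta X_1)=\partial_{\bar z}-\zeta^2\partial_z .$$

A *soliton with pole* $\mu\in D$ is a nonconstant smooth finite-energy solution of the form $U(p,-1)$. Here $U$ is rational in $\zeta$ with poles only at $\mu$ and $\sigma\mu$, is unitary for $|\zeta|=1$, equals $I$ at $\zeta=1$, and has $U^{-1}X_jU$ affine in $\zeta$. These are the solutions studied in [W, A, DT]. The simplest are Ward's *lumps*, which are travelling waves with velocity $v(\mu)$.

Let $\mathcal D$ be the set of smooth data equal to $(I,0)$ outside a compact set. Give it the direct limit of the $C^\infty$ topologies for fixed supports. Put $S(\zeta)=\Xi+V(\cdot,\zeta)$. Let $\Sigma\subset D$ be the set where $S(\zeta):\dot H^{1/2}\to\dot H^{-1/2}$ is not invertible. We will see that $\Sigma$ is discrete in $D$.

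Let $h_\theta(s)\in U(n)$ be the holonomy, from $l=-\infty$ to $l=+\infty$, of
$$\partial_lf+\tfrac12\big(P\sin\theta-Q(1-\cos\theta)\big)f=0\quad\text{along } z=e^{i\theta}(s+il),\ t=0. \tag{5}$$
This is the equation $S(e^{i\theta})f=0$. Let $\Pi_\pm$ be the projections onto positive and negative frequencies in $s$. Call the data *regular* if the Toeplitz operator $T_\theta=\Pi_-h_\theta|_{\Pi_-L^2}$ is injective for every $\theta$. This says that the Birkhoff factorizations of the holonomies do not jump. It permits solitons.

**Theorem 3 (soliton resolution).** For data in $\mathcal D$ there are solitons $J_\mu$ with poles $\mu\in\Sigma$ such that the following hold. Here $\nabla$ is the space-time gradient.

**(a)** For all data in $\mathcal D$ and every $c<1$, the function $\rho=J-I-\sum_{|v(\mu)|\le c}(J_\mu-I)$ satisfies
$$\|\rho(t)\|_{L^\infty(|z|\le c|t|)}+\|\nabla\rho(t)\|_{L^2(|z|\le c|t|)}=O(|t|^{-1})\qquad(t\to\pm\infty).$$

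**(b)** For regular data, $\Sigma$ is finite, and there are finite-energy solutions $\phi_\pm:\mathbb R^{1+2}\to\mathfrak u(n)$ of $\Box\phi_\pm=0$ with
$$\Big\|\nabla\Big(J-\sum_{\mu\in\Sigma}J_\mu-\phi_\pm\Big)(t)\Big\|_{L^2(\mathbb R^2)}=O(|t|^{-1/2})\qquad(t\to\pm\infty).$$

**(c)** On an open dense subset of $\mathcal D$, the data are regular and every $J_\mu$ is a lump.

The same solitons appear in the past and the future. They suffer no displacement from one another or from the radiation.

Theorem 2 does not assert uniqueness among all distributional solutions. For non-regular data, Theorem 3 does not describe the region $|z|/|t|\to1$.

### Sources of the method

The use of positivity to exclude jumping lines comes from Gohberg–Krein and [M]. Equation (3) is an analogue, for Cauchy data, of Sparling's equation at null infinity [N]. Geometrically, it restricts a bundle on the transport twistor space of the initial plane [BP] to the disc representing $p$. Explicit formulas have been used for critical well-posedness and soliton resolution in one space dimension in [KLV, GL, GGM]. The genericity arguments are in the spirit of [BCo, KZ].

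## 2. Proof of Theorem 1

**Lemma 1.** Let $B_1,B_2$ be smooth matrix functions of $p$ and $\zeta\in\bar D$, holomorphic in $\zeta$, with
$$B_2=-\zeta B_1^*\quad\text{for }|\zeta|=1. \tag{6}$$
Put $L_j=X_j+B_j$. Then
$$B_1=A_t+i\Phi+\zeta(A_x-iA_y),\qquad B_2=A_x+iA_y+\zeta(A_t-i\Phi)$$
with $A,\Phi$ skew-Hermitian, and $[L_1,L_2]=0$ is the monopole equation.

Suppose also that $B_j=0$ at $\zeta=1$, and $B_j=J^{-1}X_jJ$ at $\zeta=-1$ for a unitary $J$. Then, with $a=\frac12(P+iQ)$,
$$B_1=(1-\zeta)a,\quad B_2=(1-\zeta)a^*,\quad [L_1,L_2]=-\tfrac12(1-\zeta^2)(\partial_+P-\partial_yQ). \tag{7}$$

*Proof.* Comparing Fourier coefficients in (6) gives the form of $B_j$, which is the standard monopole Lax pair [DTU]. The values at $\pm1$ then determine $B_j$. The commutator equals $(1-\zeta)\big(X_1a^*-X_2a+(1-\zeta)[a,a^*]\big)$. The second factor is affine in $\zeta$, vanishes at $-1$, and equals $\partial_yQ-\partial_+P$ at $1$. ∎

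For monopole data put $V=\frac12(B_2-\zeta B_1)|_{t=0}$. This involves only $A_x,A_y,\Phi$, and it equals (2) for Ward data. It is quadratic in $\zeta$ and satisfies $V(z,\sigma\zeta)^*=\zeta^{-2}V(z,\zeta)$. Set
$$Z=z-tv(\zeta),\qquad \tilde V=V(Z,\zeta),\qquad \alpha=-t\kappa\tilde V,\qquad \mathscr D=\partial_{\bar\zeta}+\alpha .$$
The form $\alpha\,d\bar\zeta$ is smooth on all of $S^2$, and $\alpha(\sigma\zeta)^*=\bar\zeta^2\alpha(\zeta)$.

**Solving (3).** Suppose $\mathscr Df_1=\mathscr Df_2=0$. The symmetry of $\alpha$ shows that
$$f_2(\sigma\zeta)^*f_1(\zeta)\ \text{ is holomorphic on }S^2,\text{ hence constant.} \tag{8}$$
A solution that vanishes at one point therefore vanishes on the unit circle. It then vanishes identically, being a holomorphic section of a holomorphic bundle.

By Riemann–Roch the solution space has dimension at least $n$. So it has dimension exactly $n$, the operator $\mathscr D$ is onto, and evaluation at any point is an isomorphism. Thus (3) has a unique solution, and it is invertible everywhere. By (8) it is unitary on the circle. It is smooth in $p$, because $f\mapsto(\mathscr Df,f(1))$ is a smooth family of isomorphisms between Sobolev spaces.

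**Existence.** Let $T=\partial_t+v\partial_z+\bar v\partial_{\bar z}$ and $\tilde S=\Xi+\tilde V$. We have $\partial_{\bar\zeta}v=-\kappa\zeta^2$ and $\partial_{\bar\zeta}\bar v=\kappa$. Hence, for any $F(z,\zeta)$ holomorphic in $\zeta$,
$$T[F(Z,\zeta)]=0,\qquad \partial_{\bar\zeta}[F(Z,\zeta)]=-t\kappa\,(\Xi F)(Z,\zeta). \tag{9}$$
It follows that $[T,\tilde S]=0$, $[\mathscr D,\tilde S]=0$ and $[\mathscr D,T]=\kappa\tilde S$. So the operators
$$M_1=T-\bar v\tilde S=X_1-\bar v\tilde V,\qquad M_2=\zeta M_1+2\tilde S=X_2+\frac{2\tilde V}{1+|\zeta|^2}$$
commute with each other and with $\mathscr D$. Their coefficients satisfy (6).

Define $L_j=\psi^{-1}M_j\psi=X_j+B_j$. These operators commute with each other and with $\psi^{-1}\mathscr D\psi=\partial_{\bar\zeta}$, so the $B_j$ are holomorphic. They satisfy (6) because $\psi$ is unitary on the circle. Lemma 1 now gives a global monopole. At $t=0$ we have $\psi=I$ and $\frac12(L_2-\zeta L_1)=\Xi+V$, so it has the prescribed data.

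For Ward data, $\tilde V=0$ and $\psi=I$ at $\zeta=1$, so $B_j=0$ there. At $\zeta=-1$ we have $Z=z+t$ and $S(-1)=i(\partial_y+J_0^{-1}\partial_yJ_0)$. Thus $M_j$ annihilates $J_0(z+t)^{-1}$, and $L_j$ annihilates $J^{-1}$, with $J$ given by (4). By (7), $J$ solves (1). Its initial value is $J_0$. Its initial velocity is $J_1$ because $V$ determines $P|_{t=0}$.

**Uniqueness.** Given a smooth solution with Lax pair $L_j$, put
$$T_L=\frac{L_1+\bar\zeta L_2}{1+|\zeta|^2},\qquad S_L=\tfrac12(L_2-\zeta L_1).$$
Then $[T_L,S_L]=0$ and $[\partial_{\bar\zeta},T_L]=\kappa S_L$. Solve the ordinary differential equation $T_L\Gamma=0$ with $\Gamma|_{t=0}=I$. The matrix $\Gamma$ is unitary for $|\zeta|=1$.

Conjugate the two commutation relations by $\Gamma$ and integrate along $T$ from $t=0$. This gives $\Gamma^{-1}S_L\Gamma=\tilde S$ and $\Gamma^{-1}\partial_{\bar\zeta}\Gamma=\mathscr D$ as operators. Hence $\Gamma\psi$ is holomorphic and invertible in $D$ and unitary on the circle. By reflection it is independent of $\zeta$. This is uniqueness up to gauge.

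In the gauge (7), $\Gamma(1)=I$ and $\Gamma(-1)=J^{-1}J_0(z+t)$, which gives (4). ∎

## 3. Proof of Theorem 2

The main point is that (4) is continuous under weak convergence of the data. For $u\in\mathcal E$ write $\omega=J_0^{-1}(J_1,\partial_xJ_0,\partial_yJ_0)\in L^2$. If $u_k\rightharpoonup u$, then $\omega_k\rightharpoonup\omega$ in $L^2$.

### 3.1 A determinant

We use two standard facts about the Schatten classes $\mathfrak S_q$ [S; DS, §XI.9].

- Cwikel's inequality gives $\|f(z)g(-i\nabla)\|_{\mathfrak S_6}\lesssim\|f\|_{L^4}\|g\|_{L^{4,\infty}}$.
- The function $\det_3(I+K)$ is analytic on $\mathfrak S_3$, equals $1$ at $K=0$, and vanishes exactly when $I+K$ is not invertible. Both it and $\det_3(I+K)\,(I+K)^{-1}$ are bounded on bounded sets.

For $\zeta\in D$ let $K(\zeta)=\Xi^{-1}V$, acting on $\dot H^{1/2}(\mathbb R^2)$, and let $\Delta(\zeta)=\det_3(I+K(\zeta))$. The symbol of $\Xi$ is $\frac i2(\xi-\zeta^2\bar\xi)$. So the symbol of $|\Xi|^{-1/2}$ has weak $L^4$ norm $C(1-|\zeta|^4)^{-1/4}$.

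Give $\dot H^{1/2}$ the norm $\||\Xi|^{1/2}f\|_2$, which is equivalent to the usual one locally uniformly in $\zeta$. Applying Cwikel's inequality to each half of $|\Xi|^{-1/2}V|\Xi|^{-1/2}$ yields
$$\|K(\zeta)\|_{\mathfrak S_3}\lesssim|1-\zeta|\,(1-|\zeta|)^{-1/2}E^{1/2}. \tag{10}$$
Thus $\Delta$ is holomorphic and locally bounded on $D$, and tends to $1$ as $\zeta\to1$ radially. Both statements are uniform for bounded $E$. In particular its zero set $\Sigma$ is discrete.

**Lemma 2.** Let $u_k$ have bounded energy. Along a subsequence, $\Delta_k\to\Delta_\infty\not\equiv0$ locally uniformly. If $\zeta\ne0$, $\Delta_\infty(\zeta)\neq0$ and $\zeta_0\in\{\zeta,\sigma\zeta\}$, then for large $k$
$$\|F\|_4+\|\nabla F\|_{4/3}\le C\|S_k(\zeta_0)F\|_{4/3},\qquad F\in C_c^\infty(\mathbb R^2),$$
with $C$ independent of $k$.

*Proof.* The first claim follows from (10) and Montel's theorem. The second standard fact bounds $S_k(\zeta)^{-1}:\dot H^{-1/2}\to\dot H^{1/2}$ uniformly. Since $S_k(\zeta)^*=\bar\zeta^2S_k(\sigma\zeta)$, the same holds at $\sigma\zeta$. The embeddings $\dot H^{1/2}\subset L^4$ and $L^{4/3}\subset\dot H^{-1/2}$ bound $\|F\|_4$. Finally,
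$$\|\nabla F\|_{4/3}\lesssim\|\Xi F\|_{4/3}\le\|S_kF\|_{4/3}+\|V_k\|_2\|F\|_4 .\qquad∎$$

### 3.2 The formula for rough data

Fix $u\in\mathcal E$ and a point $p$, with $t\ne0$, such that $\omega(Z)\in L^2(S^2)$. Let $f\in W^{1,4/3}(S^2)\subset L^4$ solve $\mathscr Df=0$. Although $f$ need not be continuous, we can define the values needed in (3) and (4).

Put $g=J_0(Z)$ and $W=V-J_0^{-1}\Xi J_0$. Take cutoffs $\chi_\pm$ supported near $\pm1$ and equal to $1$ in smaller neighbourhoods. Define
$$\ell_+(f)=-\frac1\pi\int\frac{(\partial_{\bar\zeta}\chi_++\chi_+t\kappa V(Z,\zeta))f}{\zeta-1}\,dA,$$
$$\ell_-(f)=-\frac1\pi\int\frac{g\,(\partial_{\bar\zeta}\chi_-+\chi_-t\kappa W(Z,\zeta))f}{\zeta+1}\,dA .$$
For smooth data, (9) and the Cauchy–Pompeiu formula give $\ell_+(f)=f(1)$ and $\ell_-(f)=J_0(z+t)f(-1)$. The polynomial $V$ vanishes at $\zeta=1$, and $W$ vanishes at $\zeta=-1$. So both denominators cancel, and $\ell_\pm$ are bounded functionals on $L^2$.

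**Lemma 3.** If $f\in W^{1,4/3}$, $\mathscr Df=0$ and $\ell_+(f)=0$, then $f=0$.

*Proof.* We have $\partial_{\bar\zeta}(\chi_+f)=(\zeta-1)q$ with $q\in L^{4/3}$. The Cauchy formula gives
$$\chi_+f-\ell_+(f)=(\zeta-1)\,\big((\pi\zeta)^{-1}*q\big).$$
Hence $f/(\zeta-1)\in L^4$ near $1$.

Identity (8) still holds, since the product lies in $W^{1,1}$. The constant $f(\sigma\zeta)^*f(\zeta)$, divided by $|\zeta-1|^2$, is square integrable near $1$, so it is zero. Thus $f$ has zero trace on the circle. Consequently $f_0=1_Df$ lies in $W^{1,4/3}(\mathbb C)$ and solves the same equation.

Suppose $f_0\ne0$, and let $r$ be the maximum of $\operatorname{Re}\zeta$ on its support. Choose $\delta>0$ so that $\alpha$ has small $L^2$ norm on $D\cap\{r-\delta<\operatorname{Re}\zeta\le r\}$. For $\tau>0$,
$$\|e^{\tau\zeta}f_0\|_4\le C\|e^{\tau\zeta}\alpha f_0\|_{4/3}\le\tfrac12\|e^{\tau\zeta}f_0\|_4+C'e^{\tau(r-\delta)} .$$
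Letting $\tau\to\infty$ shows that $f_0=0$ for $\operatorname{Re}\zeta>r-\delta$, a contradiction. The other hemisphere is treated in the same way. ∎

**Proposition 4.** If $u_k$ are smooth and $u_k\rightharpoonup u$, then for each $t$ the solutions $J_k(t,\cdot)$ converge in $L^2_{\rm loc}$. The limit depends only on $u$ and $t$.

*Proof.* We may assume $t\ne0$. By energy conservation, $J_k(t,\cdot)$ is precompact in $L^2_{\rm loc}$. Consider a subsequence converging almost everywhere to some $J'$. We must identify $J'$ in terms of $u$. Pass to a further subsequence so that Lemma 2 applies and $|\omega_k|^2dA$ converges weak-$*$ to a finite measure $\nu$.

*Step 1: choice of $z$.* Put
$$N_k(z)=\int_{S^2}|\omega_k(z-tv)|^2(1-|v|^2)^{-1/4},$$
using the round area. The weight is integrable, so $\int N_k\,dA(z)$ is bounded. By Fatou's lemma, $\liminf N_k(z)<\infty$ for almost every $z$.

Discard also the countably many $z$ for which $z-tv(\zeta)$ is an atom of $\nu$, where $\zeta=0$ or $\Delta_\infty(\zeta)=0$. Fix a remaining $z$ with $J_k(t,z)\to J'(z)$, and a subsequence along which $N_k(z)$ is bounded.

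Then $\omega_k(Z)\rightharpoonup\omega(Z)$ in $L^2(S^2)$, with uniformly small norm near the unit circle. Also $g_k\to g$ boundedly in measure.

*Step 2: a uniform local estimate.* We claim that each $\zeta_0\in S^2$ has a neighbourhood $\mathcal O$ such that, for all large $k$,
$$\|f\|_{W^{1,4/3}}\le C\|\mathscr D_kf\|_{4/3},\qquad f\in C_c^\infty(\mathcal O). \tag{11}$$

Suppose $|\zeta_0|=1$, or $Z(\zeta_0)$ is not an atom of $\nu$. Then $\limsup_k\|\alpha_k\|_{L^2(\mathcal O)}$ is small for small $\mathcal O$. So (11) follows from the estimate for $\partial_{\bar\zeta}$ and Hölder's inequality.

Otherwise $Z$ is a local diffeomorphism at $\zeta_0$, and Lemma 2 applies at $\zeta_0$ by the choice of $z$. Write $f=F\circ Z$. By (9), $\mathscr D_kf=-t\kappa\,(S_k(\zeta)F)(Z)$. If $\mathcal O$ has diameter $\delta$, then
$$|(S_k(\zeta)-S_k(\zeta_0))F|\lesssim\delta\,(|\nabla F|+|\omega_k||F|).$$
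For small $\delta$ this error is absorbed by Lemma 2. This proves (11).

*Step 3: the limit.* A partition of unity and (11) give $\|f\|_{W^{1,4/3}}\le C\|f\|_2$ whenever $\mathscr D_kf=0$. So any $L^2$-bounded sequence of solutions $f_k$ has a subsequence converging strongly in $L^2$ to a solution $f\in W^{1,4/3}$ of $\mathscr Df=0$. By Step 1, $\ell_{\pm,k}(f_k)\to\ell_\pm(f)$.

If $\|\psi_k\|_2$ were unbounded, normalizing would produce a nonzero solution with $\ell_+=0$, contrary to Lemma 3. Hence $\psi_k$ converges to the unique solution $\psi$ with $\ell_+(\psi)=I$. Therefore $J'(z)=\ell_-(\psi)$, which depends only on $u$ and $p$. ∎

### 3.3 Construction of the flow

Smooth data are dense in $\mathcal E$, by the Schoen–Uhlenbeck argument: mollifications of $J_0$ are uniformly close to $U(n)$ by Poincaré's inequality, and can be projected back onto it. Each set $\{E\le E_0\}$ is compact and metrizable for weak convergence. Smooth orbits in this set are uniformly equicontinuous, because $J_t$ is bounded in $L^2$ and $P_t=Q_y-P_x$ is bounded in $H^{-1}$.

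Let smooth $u_k\rightharpoonup u$. By Arzelà–Ascoli and Proposition 4, their orbits converge in the weak metric, locally uniformly in time. The limit $\mathcal F_tu$ depends only on $u$. It solves (1), which is linear in $P$ and $Q$.

A diagonal argument shows that $\mathcal F$ is jointly weakly sequentially continuous. The group law therefore passes to the limit.

Choosing $u_k\to u$ strongly gives $E(\mathcal F_tu)\le E(u)$. Applying this to $\mathcal F_{-t}$ gives equality. Weak convergence together with convergence of the energy implies strong convergence. So $\mathcal F$ is jointly continuous on $\mathbb R\times\mathcal E$. Uniqueness of the extension follows from density. ∎

## 4. Inside the light cone

From now on the data lie in $\mathcal D$ and are supported in $|z|<R$.

We will use the following standard reduction. Near a point where a Fredholm family of index zero has a $d$-dimensional kernel, its Schur complement is a $d\times d$ matrix family $M$ with the same kernel dimensions. At that point $M=0$, and the derivative of $M$ is the derivative of the family, compressed from kernel to cokernel. For $S(\zeta)$, the functions $\det M$ and $\Delta$ vanish to the same order.

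### 4.1 The Jost solution

For $\zeta\in D$ put $w=z+\zeta^2\bar z$. Then $\Xi$ is a multiple of $\partial_{\bar w}$, with fundamental solution $(\pi w)^{-1}$. For $\zeta\notin\Sigma$ define $m=I-S(\zeta)^{-1}V$. Then
$$Sm=0,\qquad m=I-(\pi w)^{-1}*(Vm),\qquad \det m=\exp\big(-(\pi w)^{-1}*\operatorname{tr}V\big). \tag{12}$$
The last identity follows from Liouville's theorem in $w$. By elliptic regularity and the analytic Fredholm theorem, $m^{\pm1}$ are smooth in $z$ and meromorphic in $\zeta\in D$. Their pole orders are bounded independently of $z$.

Put $m_p(\zeta)=m(Z,\zeta)$. By (9), it is annihilated by $\mathscr D$, $M_1$ and $M_2$. Hence
$$\Theta=m_p^{-1}\psi$$
is meromorphic in $D$, has holomorphic nonvanishing determinant, and satisfies $\Theta^{-1}X_j\Theta=B_j$.

Where $|Z|>R$, the function $m_p$ is itself meromorphic. For $\zeta$ in a compact subset of $D\setminus\Sigma$, formula (12) gives
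$$|m_p-I|+|\partial_\zeta m_p|\lesssim|p|^{-1},\qquad|\nabla m_p|\lesssim|p|^{-2}\qquad\text{if }|Z|\gtrsim|p|\gg1. \tag{13}$$

### 4.2 The solitons

Fix $\mu\in\Sigma$. Let $b$ be the Blaschke factor with $b(\mu)=0$ and $b(1)=1$. Let $N$ bound the pole orders of $m^{\pm1}$ at $\mu$.

**Lemma 5.** There is a soliton $J_\mu=U(\cdot,-1)$ with pole $\mu$ such that:

1. $U^{-1}\Theta$ is holomorphic and invertible at $\mu$, and $b^NU^{\pm1}$ are uniformly bounded on $\bar D$.
2. If $|z-tv(\mu)|\gtrsim|p|\gg1$, then $\|U-I\|\lesssim|p|^{-1}$ and $\|\nabla U\|\lesssim|p|^{-2}$.
3. $\sup_t\int\|\nabla U\|^2dA(z)<\infty$.
4. If $\mu$ is a simple zero of $\Delta$, then $J_\mu$ is a lump.

Here $U(p,\cdot)$ lies in a fixed finite-dimensional space of rational functions, and $\|\cdot\|$ is any norm on that space.

*Proof.* Let $\mathcal H$ be the $\mathbb C^n$-valued Hardy space of $D$. Define
$$\mathcal W_p=\{f\in b^{-N}\mathcal H:\ \Theta^{-1}f\text{ is holomorphic at }\mu\}.$$
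This space is invariant under multiplication by $\zeta$. It contains $b^N\mathcal H$, with codimension $nN$ because $\det\Theta$ has neither a zero nor a pole.

By the Beurling–Lax theorem, $\mathcal W_p=U\mathcal H$ with $b^NU^{\pm1}$ inner. Thus $U$ is rational with poles only at $\mu$ and $\sigma\mu$. It is unique once we require $U(1)=I$. This proves statement 1.

Let $e_i$ be an orthonormal basis of $\mathcal W_p\ominus b^N\mathcal H$. Comparing reproducing kernels gives
$$U(\zeta)=b(\zeta)^NI+(1-\zeta)\sum_ie_i(\zeta)e_i(1)^* .$$
So $U$ is an affine function of the orthogonal projection onto $\mathcal W_p\ominus b^N\mathcal H$. That space is the kernel of a finite matrix of constant rank which depends smoothly on $p$. Hence $U$ is smooth in $p$.

In the situation of statement 2, we may take this matrix to be the map sending $f$ to the principal part of $m_pf$ at $\mu$. Apply (13) on a small fixed circle about $\mu$. The matrix differs by $O(|p|^{-1})$ from the matrix for $m_p=I$, which has the same rank. Its gradient is $O(|p|^{-2})$. This proves statement 2.

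By statement 1 and $\Theta^{-1}X_j\Theta=B_j$, the functions $U^{-1}X_jU$ are holomorphic in $D$. They satisfy (6). Lemma 1 shows that $J_\mu$ solves (1), and statement 2 shows that its energy is finite.

Suppose $J_\mu$ were constant. Then $\Xi U=0$, so $U=I$ by Liouville's theorem. Hence $m$ would be holomorphic and invertible at $\mu$. For $f\in\ker S(\mu)$, the function $m^{-1}f$ would be entire in $w$ and decay, so $f=0$. This contradicts $\mu\in\Sigma$.

For statement 3, let $\eta=e^{i\theta}$. The rotated function $U(t,\eta z,\eta\zeta)\,U(t,\eta z,\eta)^{-1}$ also gives a Lax pair as in Lemma 1. Therefore $U(p,-\eta)U(p,\eta)^{-1}$ has conserved energy, which is bounded uniformly in $\eta$ by statement 2.

Write $X_1(\eta)=n_\eta-il_\eta$, where
$$n_\eta=\partial_t+\cos\theta\,\partial_x+\sin\theta\,\partial_y,\qquad l_\eta=-\sin\theta\,\partial_x+\cos\theta\,\partial_y .$$
By (7) and unitarity, $n_\eta U(\eta)$, $l_\eta U(\eta)$ and $n_{-\eta}U(-\eta)$ are all $O(|\nabla J_\mu|)$. The conserved energy just found then bounds $n_{-\eta}U(\eta)$ in $L^2$. The fields $n_\eta,l_\eta,n_{-\eta}$ form a basis, so $\|\nabla U(t,\cdot,\eta)\|_2\le C$. Integrating in $\theta$ proves statement 3.

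For statement 4, the residue of $S^{-1}$ at a simple zero has rank one. So $m=f(z)c^*/(\zeta-\mu)+O(1)$ for a constant vector $c\ne0$. Write $\pi_c$ for the orthogonal projection onto $\mathbb Cc$, and put $e=I+(b-1)\pi_c$. Then $me$ is holomorphic at $\mu$, and its determinant has a simple zero there.

The kernel of $(me)(z,\mu)$ is therefore a line $\Lambda(z)$. It is holomorphic in $w=z+\mu^2\bar z$, because $S(\mu)(me)=0$. It tends to $\mathbb Cc$ at infinity, so it is rational in $w$. Now set
$$U'=e\,\big(I+(b^{-1}-1)\pi_{\Lambda(z-tv(\mu))}\big).$$
The matrix $m_pU'$ and its inverse are bounded near $\mu$. By uniqueness $U'=U$. Its value at $\zeta=-1$ is a constant matrix times Ward's lump. ∎

### 4.3 A variation formula

**Lemma 6.** Let $\Psi(p,\zeta)$ be smooth and invertible for $\zeta\in\bar D$, with
$$\partial_{\bar\zeta}\Psi+\beta\Psi=0,\qquad\Psi(1)=I,\qquad\Psi^*H\Psi=I\ \text{ for }\zeta=e^{i\theta}.$$
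Assume that $\beta$ is uniformly small and supported in a fixed compact subset of $D$. Assume that $H^{\pm1}$ are uniformly bounded and $H=I$ at $\zeta=\pm1$. Then $\Psi^{\pm1}$ are uniformly bounded, and for any real derivative $\delta$ in $p$,
$$(\Psi^{-1}\delta\Psi)(-1)=\frac1{2\pi i}\oint\Psi^*(\delta H)\Psi\,\frac{d\theta}{\sin\theta}+O(\|\delta\beta\|_\infty), \tag{14}$$
$$\oint\Psi^*\frac{dH}{d\theta}\Psi\,d\theta=O(\|\partial_\zeta\beta\|_\infty). \tag{15}$$
If $H\equiv I$, then also $\Psi(-1)=I+O(\|\beta\|_\infty)$.

*Proof.* The matrices $\Psi^{\pm1}$ are bounded on the circle. Each differs from a holomorphic function by a Cauchy transform of size $O(\|\beta\|_\infty\|\Psi^{\pm1}\|_\infty)$. The maximum principle then bounds them on $\bar D$.

The function $Y=\Psi^{-1}\delta\Psi$ satisfies
$$\partial_{\bar\zeta}Y=-\Psi^{-1}(\delta\beta)\Psi,\qquad Y+Y^*=-\Psi^*(\delta H)\Psi\ \text{ on the circle},\qquad Y(1)=0 .$$
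Let $Y_0$ be the Cauchy transform of $\partial_{\bar\zeta}Y$. Then $Y_0(\zeta)-Y_0(\sigma\zeta)^*$ is $O(\|\delta\beta\|_\infty)$ and is skew-Hermitian on the circle. Subtract it from $Y$ and apply the Schwarz integral formula at $\pm1$. This gives (14).

For (15), put $Y_1=\Psi^{-1}\partial_\theta\Psi$. The integrand equals $-Y_1-Y_1^*$. By Stokes' theorem, $\oint Y_1\,d\theta=-2i\int_D\Psi^{-1}(\partial_\zeta\beta)\Psi\,dA$.

If $H\equiv I$, extend $\Psi$ to the sphere by $(\Psi(\sigma\zeta)^*)^{-1}$. The extension has $\bar\partial$-derivative $O(\|\beta\|_\infty)$, so it differs from a constant by $O(\|\beta\|_\infty)$. ∎

### 4.4 Proof of Theorem 3(a)

Let $\zeta_0\in D$. Take $U$ from Lemma 5 if $\zeta_0\in\Sigma$, and $U=I$ otherwise. Choose $\chi\in C_c^\infty(D)$ equal to $1$ near $\zeta_0$, with no other point of $\Sigma$ in its support.

The map $v$ is a homeomorphism of $\bar D$. So $v(\zeta_0)$ has a neighbourhood $\mathcal O$ such that $z/t\in\mathcal O$ implies $|Z|\gtrsim|t|$ on $\bar D\cap\{\chi\ne1\}$. For large $|t|$ we then have $\alpha=0$ on that set, and $J_0(z+t)=I$. Put
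$$\tilde m=I+\chi(m_p-I),\qquad\Psi=U^{-1}\tilde m^{-1}\psi .$$
By (13) and Lemma 5, $\Psi$ satisfies the hypotheses of Lemma 6 with $H=I$ and
$$\beta=U^{-1}\tilde m^{-1}(\partial_{\bar\zeta}\chi)(m_p-I)U .$$
Here $\beta=O(|t|^{-1})$ and $\nabla\beta=O(t^{-2}+|t|^{-1}\|\nabla U\|)$. Since $J=U(-1)\Psi(-1)$, we obtain
$$|J-U(-1)|\lesssim|t|^{-1},\qquad|\nabla(J-U(-1))|\lesssim t^{-2}+|t|^{-1}\|\nabla U\|. \tag{16}$$

By statement 3 of Lemma 5, the second bound is $O(|t|^{-1})$ in $L^2(t\mathcal O)$. By statement 2, each other soliton contributes an error of the same order there. Covering $\{|v|\le c\}$ by finitely many such sets $\mathcal O$ proves (a). ∎

## 5. The radiation

### 5.1 Boundary values of the Jost solution

**Lemma 7.** For regular data, $\Sigma$ avoids a neighbourhood of the unit circle. The same neighbourhood works for all nearby data supported in $|z|<R$. The function $m$ extends smoothly and invertibly to $|\zeta|=1$, with $m(z,1)=I$ and $m(z,-1)=J_0^{-1}$.

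At $\zeta=e^{i\theta}$ and $z=e^{i\theta}(s+il)$, the matrix $m^*m=H(\theta,s)$ is independent of $l$. The matrices $H^{\pm1}$ are bounded, and
$$|\partial_\theta H|\lesssim\langle s\rangle^{-1},\qquad|\partial_sH|\lesssim|\sin\theta|\langle s\rangle^{-2},\qquad\text{where }\langle s\rangle=1+|s|. \tag{17}$$

*Proof.* Fix $\theta$, use the coordinates $(s,l)$, and write $\zeta=e^{i(\theta+\gamma)}$. Then
$$S=i\zeta\cos\gamma\,(\partial_l-\lambda\partial_s+V_\lambda),\qquad\lambda=\tan\gamma .$$
Here $V_\lambda$ is holomorphic in $\lambda$, and $|\zeta|\le1$ corresponds to $\operatorname{Im}\lambda\ge0$. On $\mathcal X_k=L^2([-R,R]_l;H^k(\mathbb R_s))$, equation (12) becomes
$$(I+G_\lambda V_\lambda)(m-I)=-G_\lambda V_\lambda,$$
$$G_\lambda f(l)=\int_{-R}^le^{\lambda(l-l')\partial_s}\Pi_+f(l')\,dl'-\int_l^Re^{\lambda(l-l')\partial_s}\Pi_-f(l')\,dl' .$$
The exponentials are contractions, and are strongly continuous for $\operatorname{Im}\lambda\geq0$.

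Split $G_\lambda V_\lambda=K^d+K^o$ into its diagonal and off-diagonal parts with respect to $\Pi_\pm$. The operator $K^d$ is a direct sum of two Volterra operators. So $(I+K^d)^{-1}$ is uniformly bounded and strongly continuous on each $\mathcal X_k$.

After Fourier transformation in $s$, the kernel of $K^o$ is bounded by $|\hat V_\lambda(\xi-\xi',l')|\,1_{\xi\xi'<0}$. This decays rapidly in $|\xi|+|\xi'|$. Hence $K^o:\mathcal X_0\to\mathcal X_k$ is Hilbert–Schmidt and norm-continuous. Consequently
$$I+G_\lambda V_\lambda=(I+K^d)(I+C_\lambda),$$
where $C_\lambda:\mathcal X_0\to\mathcal X_k$ is compact and norm-continuous in $\lambda$ and in the data.

At $\lambda=0$, a kernel element solves (5) with $\Pi_+f(-R)=0$ and $\Pi_-f(R)=0$. So $f(-R)\in\ker T_\theta=\{0\}$. It follows that $I+G_\lambda V_\lambda$ is invertible on $\mathcal X_0$ for $\lambda$ in a closed half-disc about $0$, also for nearby data. Compactness of the circle proves the claim about $\Sigma$.

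Since $C_\lambda$ is smoothing, the inverse is uniformly bounded on every $\mathcal X_k$ in the same half-disc. The derivatives $\partial_\lambda^jG_\lambda:\mathcal X_{k+j}\to\mathcal X_k$ are uniformly bounded. Therefore all $\lambda$-derivatives of $m-I$ are bounded in every $\mathcal X_k$. The equation supplies the $l$-derivatives and determines $m$ outside the strip. This gives the smooth extension, which is invertible by (12).

The stated values at $\pm1$ solve the integral equation, so they equal $m$. Since (5) has skew-Hermitian coefficient, $m^*m$ is independent of $l$. At $l=R$,
$$m=I-\Pi_+\int V_0m\,dl .$$
The integral is smooth in $(\theta,s)$ and supported in $|s|\le R$. Thus $\partial_\theta^i\partial_s^j(H-I)=O(\langle s\rangle^{-1-j})$. Since $H=I$ at $\theta=0$ and $\theta=\pi$, (17) follows. ∎

### 5.2 Proof of Theorem 3(b)

Lemma 7 shows that $\Sigma$ is finite. The symmetry $p\mapsto-p$ preserves (1), the set $\Sigma$ and the construction of the solitons. It replaces $h_\theta(s)$ by $h_\theta(-s)^{-1}$, which preserves regularity. So it suffices to treat $t\to+\infty$.

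Choose a smooth radial $\chi$ on $\bar D$ that vanishes near $\Sigma$ and equals $1$ where $|v|\ge c_0$, with $c_0<1$. Fix $c_1\in(c_0,1)$ and write $z=re^{i\vartheta}$. By (4), $J=I$ for $r\ge t+R$. We estimate $J$ in the region $c_1t\le r\le t+R$.

Put $\tilde m=I+\chi(m_p-I)$ and $\Psi=\tilde m^{-1}\psi$. Then $\Psi(-1)=J$. Lemma 6 applies with $\beta=\tilde m^{-1}(\partial_{\bar\zeta}\chi)(m_p-I)$ and boundary metric
$$H_p(\theta)=H(\theta,\tau),\qquad\tau=r\cos(\theta-\vartheta)-t .$$
By (13), $\beta$ and $\partial_\zeta\beta$ are $O(t^{-1})$, and $\nabla\beta=O(t^{-2})$.

For $|\theta-\vartheta|\le\pi$ we have $\langle\tau\rangle\gtrsim\langle t-r\rangle+t(\theta-\vartheta)^2$. Hence, for $j=0,1,2$,
$$\oint\frac{d\theta}{\langle\tau\rangle}\lesssim t^{-1/2},\qquad\oint\frac{|\theta-\vartheta|^j}{\langle\tau\rangle^2}\,d\theta\lesssim t^{-(j+1)/2}\langle t-r\rangle^{(j-3)/2}. \tag{18}$$

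Let $L=\partial_t+\partial_r$ and $\Omega=r^{-1}\partial_\vartheta$. Then $L\tau=\cos(\theta-\vartheta)-1$ and $\Omega\tau=\sin(\theta-\vartheta)$. Formulas (14), (17) and (18) give
$$|\partial_rJ|\lesssim t^{-1/2}\langle t-r\rangle^{-3/2},\qquad|\Omega J|\lesssim t^{-1}\langle t-r\rangle^{-1},\qquad|LJ|\lesssim t^{-3/2}. \tag{19}$$
Integrating the first bound from $r=t+R$ gives $|J-I|\lesssim t^{-1/2}$.

We need one further cancellation. Since $dH_p/d\theta=(\partial_\theta H)(\theta,\tau)-r\,\Omega H_p$, formulas (15), (17) and (18) imply
$$\oint\Psi^*(\Omega H_p)\Psi\,d\theta=O(t^{-3/2}).$$
Multiply (14), with $\delta=\Omega$, by $\sin\vartheta$. Write $\sin\vartheta=\sin\theta+O(|\theta-\vartheta|)$. The first part gives the integral just estimated, and the second is bounded by (18) with $j=2$. Thus
$$|\sin\vartheta\;\Omega J|\lesssim t^{-3/2}. \tag{20}$$

Equation (1) reads
$$\Box J=\big(J_tJ^{-1}J_t-J_rJ^{-1}J_r-(\Omega J)J^{-1}\Omega J\big)+\big(J_xJ^{-1}J_t-J_tJ^{-1}J_x\big).$$
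Substitute $\partial_t=L-\partial_r$ and $\partial_x=\cos\vartheta\,\partial_r-\sin\vartheta\,\Omega$. The terms quadratic in $J_r$ cancel, leaving
$$|\Box J|\lesssim\big(|LJ|+|\sin\vartheta\,\Omega J|\big)|\nabla J|+|\Omega J|^2 .$$
By (19), (20) and conservation of energy, $\|\Box J\|_{L^2(r\ge c_1t)}\lesssim t^{-3/2}$.

Let $\eta(r/t)$ be a smooth cutoff equal to $0$ for $r\le c_1t$ and to $1$ for $r\ge c_2t$, where $c_1<c_2<1$. Put $\varphi=\eta\,(J-I)$. In the transition region, (16) holds with $U=I$. So the commutator terms in $\Box\varphi$ are $O(t^{-2})$ in $L^2$, and $\|\Box\varphi\|_2\lesssim t^{-3/2}$.

Duhamel's formula now gives a finite-energy free wave $\phi_+$ with $\|\nabla(\varphi-\phi_+)\|_2\lesssim t^{-1/2}$. We may replace $\phi_+$ by its skew-Hermitian part, because $\varphi+\varphi^*=-\eta\,(J-I)^*(J-I)$ has gradient $O(t^{-1/2})$ in $L^2$.

Finally, part (a) and statement 2 of Lemma 5 show that $(1-\eta)(J-I)-\sum_\mu(J_\mu-I)$ has gradient $O(t^{-1})$ in $L^2$. Adding the two estimates proves (b). ∎

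## 6. Proof of Theorem 3(c)

By statement 4 of Lemma 5, it suffices to show that the regular data for which $\Delta$ has only simple zeros form an open dense set.

**Openness.** The symbol $h_\theta$ equals $I$ outside a compact interval. It is null-homotopic, as one sees by scaling the coefficient in (5). So $T_\theta$ is Fredholm of index zero. It depends continuously on $\theta$ and on the data, so regularity is an open condition. Lemma 7 and Rouché's theorem show that simplicity of all zeros is open among regular data.

**Regular data are dense.** We keep $J_0$ fixed and vary $P$ by $\delta P\in C_c^\infty(\mathbb R^2;\mathfrak u(n))$.

The operator $T_\theta$ is invertible whenever $\|h_\theta-I\|_\infty<1$. So for small perturbations we need only consider the compact set of $\theta$ where the original holonomy satisfies $\|h_\theta-I\|_\infty\ge\frac12$. On this set $\sin\theta\neq0$, because $h_0=h_\pi=I$. By variation of constants in (5), any $\xi\in C_c^\infty(\mathbb R;\mathfrak u(n))$ then occurs as $h_\theta^{-1}\delta h_\theta$.

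Take nonzero $f\in\ker T_\theta$ and $g\in\ker T_\theta^*$. Then $\tilde g=h_\theta^{-1}g\in\Pi_+L^2$. We claim that the real-linear map
$$\delta P\mapsto\langle g,\delta T_\theta f\rangle=\int\tilde g^*\xi f\,ds$$
is onto $\mathbb C$. If not, $cf\tilde g^*$ is Hermitian almost everywhere for some $c\neq0$. This integrable function has Fourier transform supported in $(-\infty,0]$, so being Hermitian it vanishes. That is impossible, since nonzero Hardy functions vanish only on null sets.

The triples $(\theta,f,g)$ with $f,g$ of unit norm form a compact set. So one finite-dimensional family of perturbations, with parameter $\epsilon\in\mathbb R^q$, gives surjectivity for all of them. By the same compactness, surjectivity persists for small $\epsilon$.

For each $d\ge1$, the set of $(\theta,\epsilon)$ with $\dim\ker T_\theta=d$ is locally the zero set of a Schur complement. One entry of that matrix is a submersion to $\mathbb C$. So the set is locally contained in a manifold of dimension $q-1$, and its projection to $\mathbb R^q$ has measure zero. Almost every small $\epsilon$ therefore gives regular data.

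**Simple zeros are dense.** Start with regular data and vary $P$ slightly within $|z|<R$. By Lemma 7, the total multiplicity of the zeros of $\Delta$ is locally constant. The number of distinct zeros is lower semicontinuous, and kernel dimensions are upper semicontinuous.

Hence, arbitrarily close to the given data, there is an open set of $P$ on which each zero $\mu(P)$ has constant multiplicity and $d=\dim\ker S(\mu(P))$ is constant. On this set $\mu$ is differentiable, being a simple zero of a fixed $\zeta$-derivative of $\Delta$.

The Schur complement satisfies $M(\mu(P),P)=0$. Differentiating gives $\delta M=-\delta\mu\,\partial_\zeta M$. Suppose that $d\ge2$ or $\partial_\zeta M=0$. Then there are nonzero $f\in\ker S(\mu)$ and $g\in\ker S(\mu)^*$ with $\langle g,\partial_\zeta M\,f\rangle=0$. By (2),
$$0=\langle g,\delta M\,f\rangle=-\tfrac14(1-\mu^2)\int g^*\,\delta P\,f\,dA$$
for every allowed $\delta P$. Since $\mathfrak u(n)$ spans all matrices over $\mathbb C$, this forces $fg^*=0$ on $|z|<R$.

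But $f$ and $g$ are nonzero solutions of Cauchy–Riemann systems with smooth coefficients, so their zeros are isolated. This is a contradiction. Hence $d=1$ and $\partial_\zeta M\neq0$, so every zero is simple. ∎
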